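\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ba}{\mathbf{a}}
\renewcommand{\phi}{\varphi}

\title{Large deviations for coupled K\"ahler--Einstein metrics\\
down to the stability threshold}
\author{Claude}
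\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Gibbs measures defined by a product of Slater determinants of
ample line bundles on a projective klt pair. We prove that the microscopic
stability thresholds converge to the coupled delta-invariant $\delta^\cp$, and
that for every inverse temperature $\beta>-\delta^\cp$ the empirical measure
satisfies a large deviation principle governed by the coupled free energy.
This range of $\beta$ is optimal. Aoi--Nakamura obtained the large deviation
principle for $\beta>0$ and line bundles of equal volume, conditionally on a
conjecture of Hultgren. We prove that conjecture as well.

For a single line bundle, the result settles conjectures of Berman. A log Fano
pair is uniformly Gibbs stable if and only if it is K-stable, and in that case
its canonical point processes converge to the K\"ahler--Einstein measure.
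\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a projective manifold. Berman's probabilistic approach to canonical
metrics seeks the K\"ahler--Einstein volume form as the limiting distribution
of $N$ random points on $X$, whose joint density is a power of a Slater
determinant. When $K_X$ is ample, he proved a large deviation principle (LDP)
for these points \cite{Ber17,Ber18}. The rate function is the free energy
$\Ent+\beta E$ of \cite{Ber13}, with $\beta>0$.

When $X$ is Fano, the inverse temperature is $\beta=-1$ and the density has
poles. Its integrability is measured by a lower limit $\gamma(X)$ of log
canonical thresholds on $X^N$, and $X$ is called uniformly Gibbs stable if
$\gamma(X)>1$. Berman conjectured that $\gamma(X)$ equals the stability
threshold $\delta(X)$ and that the LDP persists \cite{Ber18,Ber20}.
Fujita--Odaka \cite{FO} proved $\gamma\le\delta$ (see also \cite{Fj,BerQP}).
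The conjectures are known for log Fano curves \cite{Ber23,ABS}, where one has
the pair interaction of the vortex model \cite{CLMP,Ki}. In higher dimensions,
Gibbs stability was known in the exceptional case, where the alpha invariant
exceeds one, and for some orbifolds \cite{ABS}. The general problem is listed
as open by Xu--Zhuang \cite[Conjecture 15]{XZ}.

For a decomposition $\pm K_X=L_1+\dots+L_m$ into ample $\mathbb Q$-line
bundles, Hultgren--Witt Nystr\"om \cite{HW} defined coupled K\"ahler--Einstein
metrics $(\omega_i)_i$ by the equations $\Ric\omega_j=\mp\sum_i\omega_i$.
Aoi--Nakamura \cite{AN} introduced the corresponding free energy and Gibbs
measures. Assuming $L_1^n=\dots=L_m^n$, they proved two results on these
measures. If $K_X$ is ample and a conjecture of Hultgren \cite{Hul} is true,
then the LDP holds for $\beta>0$ \cite[Theorem 1.1]{AN}. If $X$ is Fano, then
$\gamma^\cp\le\delta^\cp$ \cite[Corollary 1.12]{AN}.

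We strengthen these results as follows.
\begin{itemize}
\item We prove Hultgren's conjecture.
\item We prove the LDP for all $\beta>-\delta^\cp$, with no condition on the
volumes or on $K_X$, and allowing klt singularities.
\item We prove the equality $\gamma^\cp=\delta^\cp$ in the same generality.
\end{itemize}

\subsection{The main theorem}

Let $(X,\Delta)$ be a projective klt pair of dimension $n\ge1$, with $\Delta$
an effective $\mathbb Q$-divisor. Let $\mu_0$ be the adapted measure of a
smooth metric on $K_X+\Delta$ \cite{BBEGZ}, normalized to have mass one. If
$X$ is smooth and $\Delta=0$, this is just a smooth volume form. Let
$L_1,\dots,L_m$ be ample $\mathbb Q$-line bundles with smooth metrics $h_i$ of
positive curvature $\omega_i$, and put $V_i=L_i^n$. The coupled
delta-invariant \cite{RTZ} is the positive number
\[
\delta^\cp:=\inf_F\frac{A_{X,\Delta}(F)}{\sum_iS_i(F)},\qquad
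S_i(F):=\frac1{V_i}\int_0^\infty\vol(L_i-\tau F)\,d\tau ,
\]
where $F$ runs over the prime divisors over $X$.

\begin{definition}
An \emph{admissible sequence} is a sequence of tuples $(N;k_1,\dots,k_m)$ of
positive integers such that each $k_iL_i$ is a line bundle, $N\to\infty$, and
$N_i:=\dim H^0(X,k_iL_i)$ satisfies $N_i\le N$ and $N_i/N\to1$.
\end{definition}

Such sequences always exist: given $N$, take the largest $k_i$ with
$N_i\le N$. For equal volumes, the choice $k_i=k$ and $N=\max_iN_i$ made in
\cite{AN} is admissible. We fix an admissible sequence and index it by $N$.

Let $\det S_i$ be the Slater determinant of an orthonormal basis of
$H^0(X,k_iL_i)$ (see \S\ref{slater}). On $X^N$ we set
\[
\Psi_i:=\frac1{k_i}\log|\det S_i(x_1,\dots,x_{N_i})|^2,\qquad
\Psi^\cp:=\sum_i\Psi_i,\qquad
Z_{N,\beta}:=\int_{X^N}e^{\beta\Psi^\cp}d\mu_0^{\otimes N}.
\]
The coupled microscopic stability threshold is
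$\gamma_N^\cp:=\sup\{\gamma\ge0\mid Z_{N,-\gamma}<\infty\}$. If
$Z_{N,\beta}<\infty$, the Gibbs measure is
$\mu^{(N)}_\beta:=Z_{N,\beta}^{-1}e^{\beta\Psi^\cp}\mu_0^{\otimes N}$. Let
$\delta_N=N^{-1}\sum_j\delta_{x_j}$ be the empirical measure, and let
\[
F^\cp_\beta(\mu):=\Ent(\mu|\mu_0)+\beta\sum_iE_i(\mu)
\]
be the coupled free energy of \cite{AN}. Here $E_i$ is the pluricomplex energy
of $L_i$, and $F_\beta^\cp(\mu):=+\infty$ if the entropy is infinite.

\begin{thm}[Theorems \ref{threshold} and \ref{LDP}]\label{main}
Along every admissible sequence the following hold.
\begin{enumerate}
\item[\rm(i)] $\lim_N\gamma^\cp_N=\delta^\cp$.
\item[\rm(ii)] For every $\beta>-\delta^\cp$ we have
$N^{-1}\log Z_{N,\beta}\to-\inf F_\beta^\cp\in\mathbb R$, and the laws
$(\delta_N)_*\mu_\beta^{(N)}$ satisfy an LDP with speed $N$ and rate function
$F^\cp_\beta-\inf F^\cp_\beta$.
\end{enumerate}
\end{thm}

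By (i), the Gibbs measures do not exist for $\beta<-\delta^\cp$ and large $N$.
The endpoint cannot be included in general, since $\gamma_N=1-1/N$ and
$\delta=1$ for $(\mathbb P^1,-K_{\mathbb P^1})$ (see \cite{ABS}).

In the applications below $\sum_iL_i=\pm(K_X+\Delta)$, and $\mu_0$ is the
measure defined by $\otimes_ih_i$.

\subsection{Canonically polarized case}

The next result is \cite[Conjecture 1]{Hul}. Hultgren proved it for toric data
under a regularity assumption.

\begin{thm}[see \S\ref{fekete}]\label{Hul}
Let $\phi_1,\dots,\phi_m$ be continuous weights on $L_1,\dots,L_m$. There is a
sequence of configurations which is asymptotically Fekete for every
$(L_i,\phi_i)$ if and only if these pairs have the same equilibrium measure.
\end{thm}

Theorem \ref{main} removes both hypotheses from \cite[Theorem 1.1]{AN}.

\begin{cor}\label{cor1}
Let $X$ be smooth, $\Delta=0$, $K_X=\sum_iL_i$ and $\beta>0$. Then the LDP
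holds, and $\delta_N$ converges in probability to the Monge--Amp\`ere measure
of the twisted coupled K\"ahler--Einstein metric.
\end{cor}

\subsection{Fano case}

As in \cite{AN}, uniform coupled Gibbs stability means
$\liminf_N\gamma_N^\cp>1$.

\begin{cor}\label{cor2}
Let $X$ be a Fano manifold with finite automorphism group, $\Delta=0$ and
$-K_X=\sum_iL_i$. A coupled K\"ahler--Einstein metric exists if and only if
$(X,\{L_i\}_i)$ is uniformly coupled Gibbs stable. In that case, under
$\mu^{(N)}_{-1}$, the empirical measure converges in probability to the
Monge--Amp\`ere measure of this metric.
\end{cor}

For $m=1$ we obtain Berman's conjectures.

\begin{cor}\label{cor3}
Every log Fano pair satisfies $\gamma(X,\Delta)=\delta(X,\Delta)$. Hence
$\gamma>1$ (resp.\ $\gamma\ge1$) if and only if the pair is K-stable (resp.\
K-semistable). In the K-stable case, the canonical point processes satisfy an
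LDP whose rate function is the normalized Mabuchi functional, and $\delta_N$
converges in probability to the normalized K\"ahler--Einstein volume form.
\end{cor}

We do not treat the variant for non-discrete automorphism groups proposed in
\cite{ABS}.

We describe the proof for $m=1$. The Gram--Schmidt process gives
$\Psi=\sum_ju_j(x_j)$, where $u_j$ is the Bergman potential of the sections
vanishing at $x_1,\dots,x_{j-1}$. The key estimate, Theorem \ref{key}, says
that $e^{-pu_j}$ has bounded integral for any prescribed $p$, except on an
exponentially small set of configurations. Under a symmetric law we may
evaluate most of the $u_j$ at one common point. Their average behaves like a
basis divisor, so its singularities are controlled by $\delta$. By the key
estimate, this average can be encoded using a negligible amount of entropy,
which lets us treat it as independent of the common point.

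Entropy methods for this problem were proposed by Berman \cite{Ber20}. The
principle that low complexity forces mean field behavior comes from
Chatterjee--Dembo \cite{CD} and Austin \cite{Au}. Our encoding discretizes
Demailly's approximation \cite{Dem}. We also use Lindeberg's replacement
method, which Chatterjee \cite{Ch} adapted to exchangeable variables.

Section 2 collects notation and known results. Section 3 proves Hultgren's
conjecture, the key estimate, and the convergence of the mean energy. Section 4
bounds the partition function and deduces Theorem \ref{main} and its
corollaries.

\section{Functionals and Slater determinants}

Let $\pi:Y\to X$ be a log resolution. We pull back all data to $Y$ without
changing notation, so each $L_i$ is big and each $\omega_i$ is semipositive.
Fix a K\"ahler metric and a smooth probability volume form $dV$ on $Y$. If $X$
is smooth and $\Delta=0$, take $Y=X$ and $dV=\mu_0$. By the klt condition,
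\[
\mu_0=f\,dV,\qquad f\in L^{p_0}(dV)\ \text{ for some }p_0>1 .
\]
The map $\pi_*$ identifies the measures of finite entropy on $Y$ and on $X$ and
preserves $F^\cp_\beta$. By the contraction principle, it suffices to prove the
LDP on the space $\cP(Y)$ of probability measures on $Y$. We metrize this
compact space by the $L^1$-Wasserstein distance $d_W$.

We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Constants $C,c>0$
may change from line to line and never depend on $N$ or on the levels $k_i$.

\subsection{Entropy and pluricomplex energy}

For probability measures $\nu$ and $\lambda$, the relative entropy satisfies
the Gibbs inequality
\begin{equation}\label{gibbs}
\int g\,d\nu\le\Ent(\nu|\lambda)+\log\int e^g\,d\lambda .
\end{equation}
Let $x=(x_1,\dots,x_N)$ have law $\nu$. We write $\nu_j$ for the conditional
law of $x_j$ given $x_1,\dots,x_{j-1}$, and put
$H_j:=\EE\,\Ent(\nu_j|dV)\ge0$. The chain rule reads
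$\sum_jH_j=\Ent(\nu|dV^{\otimes N})$. Suppose that $g$ is a random function on
$Y$ which depends only on $x_1,\dots,x_{j-1}$ and on variables independent of
$x$. Then \eqref{gibbs} gives
\begin{equation}\label{cond}
\EE\,g(x_j)\le H_j+\EE\log\int_Ye^g\,dV .
\end{equation}
Entropy relative to a product measure is superadditive over disjoint blocks of
coordinates. Applying \eqref{gibbs} to $(p_0-1)\sum_j\log f(x_j)$, we also get
\begin{equation}\label{change}
\Ent(\nu|dV^{\otimes N})\le C_0\bigl(N+\Ent(\nu|\mu_0^{\otimes N})\bigr).
\end{equation}

From here to the end of Section 3 we consider one of the $L_i$ at a time and
drop the index $i$. After rescaling, we may assume that $L$ is a line bundle.
For a bounded $\omega$-psh function $u$ and $\mu\in\cP(Y)$, put
$\omega_u=\omega+dd^cu$, $\MA(u)=\omega_u^n/V$ and
\[
\cE(u)=\frac1{(n+1)V}\sum_{j=0}^n\int_Yu\,\omega_u^j\wedge\omega^{n-j},\qquad
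E(\mu)=\sup_u\Bigl(\cE(u)-\int_Yu\,d\mu\Bigr).
\]
For $\phi\in C^0(Y)$, let $P\phi$ be the largest $\omega$-psh function below
$\phi$. The equilibrium measure of $\phi$ is $\mu_\phi=\MA(P\phi)$. We have
\cite{BB,BBGZ}
\begin{equation}\label{dual}
E(\mu)=\sup_{\phi\in C^0(Y)}\Bigl(\cE(P\phi)-\int\phi\,d\mu\Bigr),\qquad
E(\mu_\phi)=\cE(P\phi)-\int\phi\,d\mu_\phi .
\end{equation}

Let $\cC$ be the set of $\omega$-psh functions with $0\le\sup u\le1$. It is
compact in $L^1$. By the uniform Skoda theorem \cite{Ze}, there are $a,C_a>0$
such that
\begin{equation}\label{alpha}
\int_Ye^{-au}\,dV\le C_a\qquad(u\in\cC).
\end{equation}
By \eqref{gibbs}, \eqref{change} and \eqref{alpha}, a measure of finite entropy
has finite energy.

\subsection{Slater determinants and Bergman potentials}\label{slater}

Let $R=H^0(Y,kL)$ and $N=\dim R$, with the norm $\|s\|^2=\int|s|^2dV$. For an
orthonormal basis $(s_\alpha)$, put $\Psi=k^{-1}\log|\det(s_\alpha(x_j))|^2$.
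The Bergman function of a subspace $U\subset R$ is $b_U=\sum|\sigma_\alpha|^2$,
where $(\sigma_\alpha)$ is an orthonormal basis of $U$. The submean inequality
and the local holomorphic Morse inequality \cite{Ber04} give, pointwise on $Y$,
\begin{equation}\label{morse}
b_R\le Ck^n,\qquad\limsup_{k\to\infty}\frac{b_R}N\le\frac{\omega^n}{V\,dV}.
\end{equation}
If $U\ne0$, the function $u_U:=k^{-1}\log b_U$ is $\omega$-psh, and
$0\le\sup u_U\le k^{-1}\log(Ck^n)$ because $\int b_U\,dV=\dim U$. We always
take $k$ so large that $u_U\in\cC$.

For a tuple $\ba$ of points, let $U_\ba$ be the space of sections in $U$ that
vanish on $\ba$. Let $D_U(\ba)$ be the Gram determinant of the evaluation
functionals on $U$ at these points, with $D_U(\emptyset)=1$. The squared
distance from the evaluation at $x$ to their span is $b_{U_\ba}(x)$, so
\begin{equation}\label{gram}
D_U(\ba,x)=D_U(\ba)\,b_{U_\ba}(x).
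\end{equation}
If $\ba$ has at most $N-1$ entries, we put $u_\ba:=u_{R_\ba}\in\cC$. This
function decreases when points are added to $\ba$. Since
$\Psi=k^{-1}\log D_R$, we have
\begin{equation}\label{GS}
\Psi(x_1,\dots,x_N)=\sum_{j=1}^Nu_{(x_1,\dots,x_{j-1})}(x_j).
\end{equation}
Moreover, $\Psi$ is symmetric. If $N-1$ of its variables are fixed at $\ba$,
then it is either identically $-\infty$ or equal to $u_\ba$ plus a constant.

For $\phi\in C^0(Y)$ put $\Psi^\phi=\Psi-\sum_j\phi(x_j)$. Berman--Boucksom
\cite{BB} proved that
\begin{equation}\label{BB}
\lim_{k\to\infty}N^{-1}\max_{Y^N}\Psi^\phi=-\cE(P\phi).
\end{equation}
A sequence of configurations is \emph{asymptotically Fekete} if
$N^{-1}\Psi^\phi$ tends to this limit along it. Its empirical measures then
converge to $\mu_\phi$ \cite{BBWN}. The following consequence is part of
Berman's $\Gamma$-convergence theorem \cite{Ber17}.

\begin{lemma}\label{recovery}
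If $E(\mu)<\infty$, there are $z^{(k)}\in Y^N$ with $\delta_N(z^{(k)})\to\mu$
and $N^{-1}\Psi(z^{(k)})\to-E(\mu)$.
\end{lemma}

\begin{proof}
For $\mu=\mu_\phi$, take maximizers of $\Psi^\phi$ and use \eqref{dual}. In
general $\mu=\MA(u)$ with $u$ of finite energy \cite{BBGZ}. Choose continuous
$\phi_l\searrow u$. Then $P\phi_l\searrow u$, so $\mu_{\phi_l}\to\mu$ and
$E(\mu_{\phi_l})\to E(\mu)$ by continuity along decreasing sequences
\cite{BEGZ}. A diagonal argument finishes the proof.
\end{proof}

\section{Mutual Fekete sequences and the mean energy}

\subsection{Proof of Hultgren's conjecture}\label{fekete}

Fix a partition of unity $(\chi_\alpha)$ subordinate to finitely many
coordinate charts, and a radial mollifier $\varrho_\e$ supported in the
$\e$-ball of $\mathbb C^n$. For small $\e$ put
$T_\e u=\sum_\alpha\chi_\alpha\cdot(u*\varrho_\e)$, where each convolution is
taken in the corresponding chart. This is a Markov operator with a smooth
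kernel, and it does not depend on $L$. For $u\in\cC$,
\begin{equation}\label{T}
u-C\e^2\le T_\e u\le1,\qquad T_\e u\text{ is $C_\e$-Lipschitz}.
\end{equation}
The first inequality is the submean inequality for $u$ plus a local potential
of $\omega$. The Lipschitz bound holds because $\cC$ is bounded in $L^1$.

For $\mu\in\cP(Y)$, define $\mu_\e$ by $\int g\,d\mu_\e=\int T_\e g\,d\mu$. It
is a probability measure with bounded density.

\begin{lemma}\label{iid}
If $E(\mu)<\infty$, then
$\liminf_kN^{-1}\int\Psi\,d\mu_\e^{\otimes N}\ge-E(\mu)-C\e^2$.
\end{lemma}

\begin{proof}
Let $\Psi_\e$ be obtained by applying $T_\e$ to $\Psi$ in every variable. By
\eqref{T} we have $\Psi_\e\ge\Psi-CN\e^2$, and $\Psi_\e$ is $C_\e$-Lipschitz in
each variable. It is also symmetric, and the distance $d_W$ between two
empirical measures is realized by a permutation. Therefore
\[
N^{-1}\Psi_\e(x)\ge N^{-1}\Psi(z^{(k)})-C\e^2
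-C_\e\,d_W\bigl(\delta_N(x),\delta_N(z^{(k)})\bigr),
\]
where $z^{(k)}$ is given by Lemma \ref{recovery}. Integrate against
$\mu^{\otimes N}$ and use the law of large numbers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Hul}]
We work along an arbitrary admissible sequence. This covers the normalization
of volumes used in \cite{Hul}. Necessity follows from \cite{BBWN}, as noted in
\cite{Hul}. Conversely, let $\mu$ be the common equilibrium measure. Consider
on $Y^N$ the functions
\[
d_i:=N_i^{-1}\bigl(\max\Psi_i^{\phi_i}-\Psi_i^{\phi_i}\bigr)\ge0 .
\]
By \eqref{BB}, \eqref{dual} and Lemma \ref{iid},
\[
\limsup_N\int d_i\,d\mu_\e^{\otimes N}
\le C\e^2+\int(T_\e\phi_i-\phi_i)\,d\mu .
\]
The right hand side tends to $0$ with $\e$. Hence $\min_{Y^N}\sum_id_i\to0$,
and the minimizers form the required sequence.
\end{proof}

\subsection{Integrability of the Bergman potentials}

For $p\ge1$ put
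$\Lambda_p(\ba):=\log^+\int_Ye^{-pu_\ba}dV\in[0,\infty]$. The point of the
next theorem is that $p$ is arbitrary, while the exponent $cN$ is proportional
to $N$.

\begin{thm}\label{key}
For every $p\ge1$ there are $c,C>0$ such that, for all large $k$ and all
$j\le N-1$,
\[
\int_{Y^j}e^{cN\Lambda_p(\ba)}\,dV^{\otimes j}(\ba)\le e^{CN}.
\]
\end{thm}

We need two lemmas. The first shows that a large integral is detected on a
single ball.

\begin{lemma}\label{ball}
For every $p\ge1$ there are $\e\in(0,1)$ and $M_0\ge1$ with the following
property. If $u\in\cC$, $M\ge M_0$ and $\int e^{-pu}dV>e^M$, then $u\le-\e M$
on some ball of radius $e^{-M}$.
\end{lemma}

\begin{proof}
The psh functions $w\le0$ on the unit ball of $\mathbb C^n$ with
$\sup_{|\zeta|\le1/e}w\ge-1$ form a compact family. By \cite{Ze}, there is
$a_n\in(0,1]$ such that $\int_{|\zeta|<1/e}e^{-a_nw}\le C$ for all of them. Put
$\e=a_n/(2p)$, and assume that $\sup_Bu>-\e M$ for every ball $B$ of radius
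$e^{-M}$.

Take finitely many charts $\{|z|<3\}$ whose unit balls cover $Y$, and on which
$\omega=dd^cg$ with $g$ bounded. In such a chart $v=u+g$ is psh. For $|y|<1$,
the function $\psi(t)=\sup_{|z-y|\le e^t}v$ is convex and increasing for
$t\le0$. Let $r=e^{t_0}=Ce^{-M}$, with $C$ so large that $\{|z-y|\le r\}$
contains a ball of radius $e^{-M}$. Then $\psi(t_0)\ge-\e M-C$ and
$\psi(0)\le C$. For large $M$, convexity gives
\[
\psi(t_0+1)-\psi(t_0)\le\frac{\psi(0)-\psi(t_0)}{|t_0|}\le2\e .
\]
Thus $w(\zeta)=(v(y+er\zeta)-\psi(t_0+1))/(2\e)$ belongs to the family above,
and
\[
\int_{|z-y|<r}e^{-pv}\le Cr^{2n}e^{-p\psi(t_0+1)}\le Cr^{2n}e^{M/2}.
\]
Covering $Y$ by $O(r^{-2n})$ such balls, we get
$\int e^{-pu}dV\le Ce^{M/2}\le e^M$ for large $M$.
\end{proof}

The second lemma estimates the probability that an overdetermined
interpolation problem has an approximate solution.

\begin{lemma}\label{over}
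Let $U\subset R$ have codimension at least $r$, and assume $C_ae^{-at}\le1$.
Consider the set of $(x_1,\dots,x_{N-1})\in Y^{N-1}$ for which some $s\in U$
with $\|s\|=1$ satisfies $|s(x_j)|^2<N^{-2}e^{-kt}$ for all $j$. Its volume is
at most $2^N(C_ae^{-at})^r$.
\end{lemma}

\begin{proof}
Given such a configuration, choose $I\subset\{1,\dots,N-1\}$ maximizing
$e^{kt|I|}D_U(x_I)$, where $x_I=(x_j)_{j\in I}$. Write $U_I=U_{x_I}$. Then
$D_U(x_I)>0$, so $\dim U_I=\dim U-|I|$. By \eqref{gram} and maximality,
\[
b_{U_I}(x_j)\le e^{-kt}\quad(j\notin I),\qquad
b_{U_{I\setminus\{j\}}}(x_j)\ge e^{-kt}\quad(j\in I).
\]
Suppose that $|I|=\dim U$. By the second inequality, the Lagrange basis
$(\ell_j)_{j\in I}$ of $U$, normalized by $|\ell_j(x_j)|=1$, satisfies
$\|\ell_j\|^2\le e^{kt}$. Then
$1=\|s\|\le\sum_{j\in I}|s(x_j)|\,\|\ell_j\|<1$, which is absurd.

Hence $|I|\le\dim U-1$. So $U_I\neq0$, and at least $r$ indices lie outside
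$I$. For fixed $I$ and $x_I$, each of the corresponding points lies in
$\{u_{U_I}\le-t\}$. By \eqref{alpha}, this set has volume at most
$C_ae^{-at}$. It remains to sum over $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Since $\Lambda_p$ increases when points are added, we may assume $j=N-1$. Take
$\e$ and $M_0$ from Lemma \ref{ball} and let $M\ge M_0$. We will enlarge $M_0$
several times, independently of $k$. There is a family of at most $Ce^{2nM}$
balls of radius $e^{-M}/2$ such that every ball of radius $e^{-M}$ contains one
of them. If $\Lambda_p(\ba)>M$, then
\begin{equation}\label{small}
u_\ba\le-\e M\quad\text{on }B
\end{equation}
for some $B$ in this family. We fix $B$ and put
$Q(s)=|B|^{-1}\int_B|s|^2dV$, where $|B|=\int_BdV$.

We first find a large subspace on which $Q$ is not too small. By \eqref{alpha}
and Jensen's inequality, there is $C_1\ge1$, independent of $M$ and $B$, such
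that $|B|^{-1}\int_Bu\,dV\ge-C_1M$ for all $u\in\cC$. Put
$\ell=\lfloor\e k/(4C_1)\rfloor$. There is a section $\tau$ of $(k-\ell)L$ with
\[
|\tau|\le1\text{ on }Y,\qquad|\tau|^2\ge e^{-C_2k}\text{ on }B .
\]
To see this, choose $k_0$ such that $lL$ is base point free for all $l\ge k_0$.
If $M_0$ is large, each $lL$ with $k_0\le l<2k_0$ has a section of sup norm one
which is bounded below on $B$ by a uniform constant. We take for $\tau$ a
product of such sections.

If $\sigma\in H^0(Y,\ell L)$ and $\sup|\sigma|=1$, then
$\ell^{-1}\log|\sigma|^2\in\cC$. For $M_0\ge4C_2/\e$, Jensen's inequality gives
\[
Q(\tau\sigma)\ge e^{-C_2k-C_1\ell M}\ge e^{-k\e M/2}\|\tau\sigma\|^2 .
\]
Let $U\subset R$ be the span of the eigenvectors of $Q$ with eigenvalue less
than $e^{-k\e M/2}$. Then $U\cap\tau H^0(Y,\ell L)=0$. Since $L$ is big, $U$
has codimension at least $\theta N$ for large $k$, where $\theta>0$ is
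independent of $k$, $M$ and $B$. Note that $U$ does not depend on $\ba$.

Now assume \eqref{small}, and take $s\in R_\ba$ with $\|s\|=1$. Since
$|s|^2\le e^{ku_\ba}$, we have $Q(s)\le e^{-k\e M}$. Write $s=s'+s''$ with
$s'\in U$ and $s''\perp U$. Then $\|s''\|^2\le e^{-k\e M/2}$. At every point of
$\ba$, \eqref{morse} gives
\[
\frac{|s'|^2}{\|s'\|^2}=\frac{|s''|^2}{\|s'\|^2}\le2Ck^ne^{-k\e M/2}
<N^{-2}e^{-k\e M/4}
\]
for large $k$, uniformly in $M\ge M_0$. We apply Lemma \ref{over} with
$t=\e M/4$ and sum over $B$. For suitable $c,C$ and large $k$, this gives
\[
dV^{\otimes(N-1)}\{\Lambda_p>M\}
\le Ce^{2nM}2^N\bigl(C_ae^{-a\e M/4}\bigr)^{\theta N}\le e^{N(C-2cM)} .
\]
After enlarging $C$, the last bound holds for all $M\ge0$. Integration in $M$
proves the theorem.
\end{proof}

\subsection{Convergence of the mean energy}

\begin{thm}\label{mean}
Assume $\Ent(\mu|dV)<\infty$. Let $\nu=\nu^{(k)}$ be probability measures on
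$Y^N$, defined for a sequence $k\to\infty$, such that
\begin{enumerate}
\item[\rm(a)] the density of $\nu$ with respect to $dV^{\otimes N}$ has
$L^{p_0}$-norm at most $e^{CN}$;
\item[\rm(b)] $\nu$ is invariant under permutations of the first $q$
coordinates, where $q/N\to1$;
\item[\rm(c)] $\int d_W(\delta_N,\mu)\,d\nu\to0$.
\end{enumerate}
Then $N^{-1}\int\Psi\,d\nu\to-E(\mu)$.
\end{thm}

\begin{proof}
By \eqref{BB} and (c), the upper limit is at most $\int\phi\,d\mu-\cE(P\phi)$
for every $\phi\in C^0(Y)$. By \eqref{dual} it is at most $-E(\mu)$. For the
lower bound, let $x$ have law $\nu$. By (a) and Jensen's inequality,
$\sum_jH_j\le CN$.

\smallskip\noindent\emph{Step 1. We have
$N^{-1}\sum_j\EE\,d_W(\nu_j,\mu)\to0$.}
Let $j\le q-\sqrt N$, and let $\hat\nu_j$ be the empirical measure of
$x_j,\dots,x_q$. By (b), $\nu_j=\EE[\hat\nu_j\mid x_1,\dots,x_{j-1}]$. Given
$\hat\nu_1$, the points $x_j,\dots,x_q$ are a sample without replacement of
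size at least $\sqrt N$. So
$\EE|\int g\,d(\hat\nu_j-\hat\nu_1)|\le N^{-1/4}\sup|g|$ for $g\in C^0(Y)$.
Together with (c), this shows that $\EE|\int g\,d(\nu_j-\mu)|\to0$ uniformly in
$j$. By the Arzel\`a--Ascoli theorem, $\EE\,d_W(\nu_j,\mu)\to0$ uniformly in
$j$. The remaining $o(N)$ terms of the sum are bounded.

\smallskip\noindent\emph{Step 2. We have
$\vartheta(\e):=\sup_{u\in\cC}\int|T_\e u-u|\,d\mu\to0$ as $\e\to0$.}
The operators $T_\e$ are uniformly bounded on $L^1(dV)$ and converge strongly
to the identity. Since $\cC$ is compact, the claim holds with $dV$ in place of
$\mu$. Write $\mu=g\,dV$. It remains to control the integral over $\{g>t\}$ for
large $t$. By \eqref{T} and Young's inequality, it is at most
\[
\int_{\{g>t\}}(C-u)g\,dV
\le\frac2a\int_{\{g>t\}}\bigl(e^{a(C-u)/2}+g\log g\bigr)dV .
\]
By \eqref{alpha} and the Cauchy--Schwarz inequality, this tends to $0$ as
$t\to\infty$, uniformly in $u$.

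\smallskip\noindent\emph{Step 3. Replacement.}
Fix $\e>0$ and $p\ge1$. Let $y$ have law $\mu_\e^{\otimes N}$ and be
independent of $x$. Put $\ba_j=(x_1,\dots,x_{j-1},y_{j+1},\dots,y_N)$ and
$u_j=u_{\ba_j}$. Replacing one variable at a time, we get almost surely
\begin{equation}\label{lind}
\Psi(x)-\Psi(y)=\sum_j\bigl(u_j(x_j)-u_j(y_j)\bigr).
\end{equation}
The density of $\ba_j$ has $L^{p_0}$-norm at most $e^{C_\e N}$. By H\"older's
inequality and Theorem \ref{key}, there are $c'>0$ and $t=t(p,\e)$ with
$\EE\,e^{c'N(\Lambda_{2p}(\ba_j)-t)}\le1$. In particular
$\EE(\Lambda_{2p}(\ba_j)-t)_+\le1$ for large $k$.

Take $\eta>0$ so small that $p\|T_\eta u-u\|_{L^1(dV)}\le e^{-2p-t}$ for all
$u\in\cC$. Put $w_j=T_\eta u_j-u_j$, so that $w_j\le1-u_j$. We split $Y$
according to whether $pw_j\le1$, and use the Markov and Cauchy--Schwarz
inequalities on the other part. This gives
\[
\int e^{pw_j}dV\le e+e^{(\Lambda_{2p}(\ba_j)-t)/2}.
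\]
Hence $\EE\,w_j(x_j)\le(H_j+3)/p$ by \eqref{cond}. Next, by \eqref{T} and
Step 2,
\begin{align*}
\EE\,(T_\eta u_j)(x_j)-\EE\,u_j(y_j)
&=\EE\Bigl(\int T_\eta u_j\,d\nu_j-\int T_\e u_j\,d\mu\Bigr)\\
&\ge-C_\eta\,\EE\,d_W(\nu_j,\mu)-\vartheta(\eta)-\vartheta(\e).
\end{align*}
We insert these two bounds in \eqref{lind}. By Step 1 and Lemma \ref{iid},
\[
\liminf_kN^{-1}\EE\,\Psi(x)
\ge-E(\mu)-C\e^2-\vartheta(\e)-\vartheta(\eta)-C/p,
\]
where $C$ is independent of $\e$, $p$ and $\eta$. Let $\eta\to0$, then
$p\to\infty$, and then $\e\to0$.
\end{proof}

\section{Gibbs stability and the large deviation principle}

We return to $L_1,\dots,L_m$ and an admissible sequence. Put
$\omega=\sum_i\omega_i$ and $q=\min_iN_i$. Then $q/N\to1$, and $\Psi^\cp$ is
symmetric in its first $q$ variables. For $x\in Y^N$ and $j\le N_i$, let
$u_{i,j}$ be the potential $u_{(x_1,\dots,x_{j-1})}$ for $k_iL_i$. By
\eqref{GS},
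\[
\Psi^\cp(x)=\sum_i\sum_{j\le N_i}u_{i,j}(x_j).
\]
For $J\le N$ we define the averaged potential
\[
\bar u_J:=\frac1N\sum_i\sum_{j\le\min(J,N_i)}u_{i,j}.
\]
It is $\omega$-psh, bounded above by $m$, and smooth on a nonempty Zariski open
set.

\subsection{Uniform integrability of the averaged potentials}

The next lemma is an effective form of the semicontinuity theorem of
Demailly--Koll\'ar \cite{DK}, which Darvas--Zhang \cite{DaZ} extended to klt
pairs. We prove the version we need by a cut-off argument in the spirit of
Guan--Zhou \cite{GZ}.

\begin{lemma}\label{DK}
Let $0<\gamma<\gamma'$. There are $c_0,C>0$ with the following property. Let
$u\le m$ be $\omega$-psh and smooth on a nonempty Zariski open set. If
$\mu_0\{u<-t\}\le c_0e^{-\gamma't}$ for some $t\ge0$, then
$\int e^{-\gamma u}d\mu_0\le Ce^{\gamma t}$.
\end{lemma}

\begin{proof}
Choose a very ample line bundle $G$ on $X$ with a smooth metric whose curvature
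satisfies $\Theta_G+\Ric\mu_0>\gamma'\omega$ on
$X_{\rm reg}\setminus\operatorname{Supp}\Delta$. Let $X_0$ be an affine open
subset of this locus over which $\pi$ is an isomorphism and $u$ is smooth. Put
\[
\psi=\gamma u+(\gamma'-\gamma)\log(e^u+e^{-t}).
\]
Then $\gamma'u\le\psi\le\gamma u+C$. The form $\Theta_G+\Ric\mu_0+dd^c\psi$ is
positive on $X_0$, and it dominates
$c\sqrt{-1}\,\partial u\wedge\bar\partial u$ on $\Omega=\{-t-1<u<-t\}$.

Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$
and to $1$ on $[0,\infty)$. Let $\sigma$ belong to a fixed basis of $H^0(X,G)$.
We regard sections of $G$ as $(n,0)$-forms with values in $G-K_{X_0}$.
H\"ormander's $L^2$-estimate on the Stein manifold $X_0$ (see \cite{Dem}) gives
a solution of $\bar\partial w=\bar\partial(\chi(u+t)\sigma)$ with
\[
\int|w|^2e^{-\psi}d\mu_0\le C\int_\Omega e^{-\psi}d\mu_0
\le Ce^{\gamma't}\mu_0\{u<-t\}\le Cc_0 .
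\]
The section $\sigma'=\chi(u+t)\sigma-w$ is holomorphic on $X_0$. For $c_0\le1$
it satisfies
\[
\int|\sigma'-\sigma|^2d\mu_0\le Cc_0,\qquad
\int|\sigma'|^2e^{-\gamma u}d\mu_0\le Ce^{\gamma t},
\]
with $C$ independent of $u$, $t$ and $c_0$.

Since $\Delta\ge0$, the measure $\mu_0$ locally dominates a volume form on
$X_{\rm reg}$. So $\sigma'$ extends to $X_{\rm reg}$, and then to $X$ by
normality. All norms on $H^0(X,G)$ are equivalent and $G$ has no base points.
Hence, if $c_0$ is small, the sum of the $|\sigma'|^2$ over the basis is
bounded below on $X$ by a uniform positive constant. The second estimate now
proves the lemma.
\end{proof}

\begin{prop}\label{flag}
If $0<\gamma<\delta^\cp$, there is $C$ such that
$\int e^{-\gamma\bar u_J}d\mu_0\le C$ for all large $N$, all $x\in Y^N$ and all
$J\le N$.
\end{prop}

\begin{proof}
Since $\bar u_J\ge\bar u_N-m$, we may take $J=N$. Suppose that the integrals
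tend to infinity along a sequence of configurations with $N\to\infty$. After
passing to a subsequence, we have convergence in $L^1$ and almost everywhere,
\[
\bar u_N\to u,\qquad u_{i,\lceil tN_i\rceil}\to u_i^t\quad
(t\in\mathbb Q\cap(0,1]).
\]
Here $u$ is $\omega$-psh, and $u_i^t$ is $\omega_i$-psh with $u^t_i\le0$.

Let $t<1$. The space $U$ defining $u_{i,\lceil tN_i\rceil}$ has dimension at
least $(1-t)N_i$, and $b_U\to0$ almost everywhere on $\{u_i^t<0\}$. By
\eqref{morse} and the reverse Fatou lemma,
\[
(1-t)V_i\le V_i\limsup\int\frac{b_U}{N_i}\,dV\le\int_{\{u_i^t=0\}}\omega_i^n .
\]
Di Nezza--Trapani \cite{DNT} proved that, for an $\omega_i$-psh function
$v\le0$, the non-pluripolar product $\langle(\omega_i+dd^cv)^n\rangle$ equals
$\omega_i^n$ on $\{v=0\}$. So $\omega_i+dd^cu_i^t$ has non-pluripolar mass at
least $(1-t)V_i$.

Let $F$ be a prime divisor on a smooth projective model over $Y$. We write
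$\ord_F$ for the generic Lelong number along $F$, normalized by
$\ord_F\log|g|^2=\ord_Fg$ for holomorphic $g$. Put $\tau=\ord_Fu_i^t$. On this
model, $\omega_i+dd^cu_i^t-\tau[F]$ is a positive current with the same
non-pluripolar mass. This mass is at most the volume of its class
\cite{BEGZ}. Hence
\[
\ord_Fu_i^t\le\tau_i(t):=\sup\{\tau\ge0\mid\vol(L_i-\tau F)\ge(1-t)V_i\}.
\]
The function $\tau_i$ is bounded and increasing on $(0,1)$, and
$\int_0^1\tau_i\,dt=S_i(F)$ by Fubini's theorem. Since $u_{i,j}$ decreases in
$j$, we have $u\ge r^{-1}\sum_i\sum_{l=1}^ru_i^{l/r}$ for every integer $r\ge1$.
As $\ord_Fu_i^1$ is finite, letting $r\to\infty$ yields
\begin{equation}\label{val}
\ord_Fu\le\sum_iS_i(F)\le A_{X,\Delta}(F)/\delta^\cp .
\end{equation}

We claim that $e^{-\gamma'u}\in L^1(\mu_0)$ for $0<\gamma'<\delta^\cp$. Write
$\pi^*(K_X+\Delta)=K_Y+D_1-D_0$, where $D_0\ge0$ is integral and $D_1$ has
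simple normal crossings and coefficients in $[0,1)$. Then $f$ is comparable to
$|s_{D_0}|^2|s_{D_1}|^{-2}$, and $\ord_FD_1\le CA_{X,\Delta}(F)$ for all $F$.
Put $\psi=\gamma'u+\log|s_{D_1}|^2$. By \eqref{val}, there is $\e>0$ such that
\[
(1+\e)\ord_F\psi\le A_Y(F)+\ord_FD_0\quad\text{for all }F.
\]
By the valuative criterion of integrability (\cite{BFJ},
\cite[Appendix B]{BBJ}), this implies that $|s_{D_0}|^2e^{-\psi}$ is
integrable, which is the claim.

Fix $\gamma'\in(\gamma,\delta^\cp)$ and let $c_0$ be as in Lemma \ref{DK}. By
the claim, $\mu_0\{u\le-t\}<c_0e^{-\gamma't}$ for some $t\ge0$. Since
$\bar u_N\to u$ almost everywhere, $\mu_0\{\bar u_N<-t\}\le c_0e^{-\gamma't}$
for large $N$. Lemma \ref{DK} then bounds $\int e^{-\gamma\bar u_N}d\mu_0$,
which is a contradiction.
\end{proof}

\subsection{An upper bound for the partition function}

We first discretize Demailly's approximation of psh functions.

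\begin{lemma}\label{code}
Let $p\ge1$. There are a constant $C$, a countable family of continuous
functions $v_\kappa$ on $Y$, and weights $w_\kappa>0$ with
$\sum_\kappa w_\kappa\le1$, with the following property. To each $\omega$-psh
function $u\le m$ with $\Lambda:=\log^+\int e^{-pu}dV<\infty$ one can
measurably assign an index $\kappa$ such that
\[
v_\kappa\ge u,\qquad\int e^{p(v_\kappa-u)}dV\le C,\qquad
\log(1/w_\kappa)\le C(1+\Lambda).
\]
\end{lemma}

\begin{proof}
Let $G$ be a very ample line bundle on $Y$, with a smooth metric whose
curvature is sufficiently positive depending on $p$. Put $D=\dim H^0(Y,G)$. For
a positive definite Hermitian form $Q$ on this space, let
$b_Q=\sup_{\sigma\ne0}|\sigma|^2/Q(\sigma)$. The form
$Q_u(\sigma)=\int|\sigma|^2e^{-pu}dV$ satisfies
\[
C_1b_{Q_u}\ge e^{pu},\qquad\int b_{Q_u}e^{-pu}dV=D,
\]
with $C_1$ independent of $u$. The inequality is the Ohsawa--Takegoshi
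extension theorem from a point (see \cite{Dem}). The equality follows by
writing $b_{Q_u}$ in an orthonormal basis.

In a fixed basis we have $c_1I\le Q_u\le Ce^\Lambda I$. Choose a lattice in the
space of Hermitian matrices such that every Hermitian matrix lies within
$c_1/2$ of it in the operator norm. Let $\kappa$ range over the positive
definite points of this lattice, and put
\[
v_\kappa=p^{-1}\log(2C_1b_\kappa),\qquad
w_\kappa=c\,(1+\|\kappa\|)^{-D^2-1}.
\]
We assign to $u$ a lattice point $\kappa$ nearest to $Q_u$. Then
$Q_u/2\le\kappa\le2Q_u$, and the three properties follow.
\end{proof}

\begin{thm}\label{moment}
If $0<\gamma<\delta^\cp$, then $Z_{N,-\gamma}\le e^{CN}$ for all large $N$.
\end{thm}

\begin{proof}
Let $\nu$ be a probability measure on $Y^N$ which has a bounded density with
respect to $\mu_0^{\otimes N}$ and is symmetric in the first $q$ variables. Put
$H=N^{-1}\Ent(\nu|\mu_0^{\otimes N})$. We will show that, for large $N$ and
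uniformly in $\nu$,
\begin{equation}\label{goal}
-N^{-1}\EE\,\Psi^\cp\le H/\gamma+C .
\end{equation}
This suffices. Indeed, take
$\nu=Z_t^{-1}\min(e^{-\gamma\Psi^\cp},t)\,\mu_0^{\otimes N}$, where $Z_t$ is the
normalizing constant. Then
$\log Z_t\le-\gamma\EE\,\Psi^\cp-NH\le\gamma CN$, and we let $t\to\infty$.

Fix $\gamma'\in(\gamma,\delta^\cp)$ and $\e>0$ with
$(1+\e)/\gamma'+3\e\le1/\gamma$. By \eqref{change} we have
$\sum_jH_j\le C_0N(1+H)$. Theorem \ref{key} and \eqref{gibbs} therefore give,
for every $p\ge1$ and large $N$,
\begin{equation}\label{EL}
\EE\log^+\int e^{-pu_{i,j}}dV\le C_p(1+H)\qquad(j\le N_i).
\end{equation}
For a small $\eta>0$, put $r=\lceil\eta N\rceil$ and $J=q-r$. Then
$N-J\le2\eta N$ for large $N$.

\smallskip\noindent\emph{Step 1. The terms with $j>J$.}
By \eqref{cond} and \eqref{EL}, we have
$-\EE\,u_{i,j}(x_j)\le H_j/p+C_p(1+H)$. Hence
\begin{equation}\label{s1}
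-\frac1N\sum_i\sum_{J<j\le N_i}\EE\,u_{i,j}(x_j)
\le m\Bigl(\frac{C_0}p+2\eta C_p\Bigr)(1+H)\le\e(1+H),
\end{equation}
if we choose first $p$ large and then $\eta$ small. We also require
$(1-2\eta)^{-1}\le1+\e$, and we now fix $\eta$.

\smallskip\noindent\emph{Step 2. Symmetry and encoding.}
Let $j\le J<l\le q$. Exchanging $x_j$ and $x_l$ changes neither $\nu$ nor
$u_{i,j}$, so $\EE\,u_{i,j}(x_j)=\EE\,u_{i,j}(x_l)$. Thus
\begin{equation}\label{s2}
\frac1N\sum_i\sum_{j\le J}\EE\,u_{i,j}(x_j)=\frac1r\sum_l\EE\,\bar u_J(x_l),
\end{equation}
where from now on $l$ runs over $J+1,\dots,q$.

Fix $p'\ge\max\{1,C_0/(\eta\e)\}$. We have $\bar u_J\ge\sum_i(u_{i,J}-1)$, so
H\"older's inequality and \eqref{EL} give
$\EE\log^+\int e^{-p'\bar u_J}dV\le C(1+H)$. Apply Lemma \ref{code} to
$\bar u_J$ with exponent $p'$. We obtain a random index $\kappa$, depending
only on $x_1,\dots,x_J$, such that
\begin{equation}\label{cost}
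\EE\log(1/w_\kappa)\le C(1+H).
\end{equation}
By \eqref{cond}, the error made in replacing $\bar u_J$ by $v_\kappa$ satisfies
\begin{equation}\label{s3}
\frac1r\sum_l\EE\,(v_\kappa-\bar u_J)(x_l)
\le\frac1{rp'}\sum_l(H_l+C)\le\e(1+H)+C .
\end{equation}

\smallskip\noindent\emph{Step 3. The main term.}
Let $C_1$ be the constant of Proposition \ref{flag} for $\gamma'$. Let
$\mathcal I$ be the set of indices $\iota$ with
$\int e^{-\gamma'v_\iota}d\mu_0\le C_1$. Since $v_\kappa\ge\bar u_J$, we have
$\kappa\in\mathcal I$. The function
\[
g(x_{J+1},\dots,x_q):=\log\sum_{\iota\in\mathcal I}w_\iota
\prod_le^{-\gamma'v_\iota(x_l)}
\]
satisfies $\int e^gd\mu_0^{\otimes r}\le C_1^r$. The first $q$ coordinates
contain $\lfloor q/r\rfloor$ disjoint blocks of size $r$, all with the same
law. By superadditivity, the entropy of this law relative to
$\mu_0^{\otimes r}$ is at most $NH/\lfloor q/r\rfloor\le(1+\e)rH$. So
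\eqref{gibbs} and \eqref{cost} give
\begin{equation}\label{s4}
-\frac{\gamma'}r\sum_l\EE\,v_\kappa(x_l)
\le\frac{\EE\,g+\EE\log(1/w_\kappa)}r
\le(1+\e)H+\log C_1+\frac{C(1+H)}r .
\end{equation}
The last term is at most $\gamma'\e(1+H)$ for large $N$. Combining
\eqref{s1}, \eqref{s2}, \eqref{s3} and \eqref{s4}, we obtain
\[
-N^{-1}\EE\,\Psi^\cp\le\Bigl(\frac{1+\e}{\gamma'}+3\e\Bigr)H+C,
\]
which implies \eqref{goal}.
\end{proof}

\subsection{The microscopic stability threshold}

\begin{thm}\label{threshold}
We have $\lim_N\gamma_N^\cp=\delta^\cp$.
\end{thm}

\begin{proof}
Theorem \ref{moment} gives $\liminf\gamma_N^\cp\ge\delta^\cp$. For the converse
we follow Fujita--Odaka \cite{FO}. Let $F$ be a prime divisor on a smooth
model, given by $z_1=0$ in a small coordinate polydisc around a general point.
The part $\Omega_\rho$ of this polydisc where $|z_1|<\rho$ satisfies
$\mu_0(\Omega_\rho)\ge c\rho^{2A_{X,\Delta}(F)}$.

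Take a basis of $H^0(X,k_iL_i)$ compatible with the filtration by $\ord_F$, and
write the sum of its vanishing orders as $k_iN_iS_{i,k_i}$. Then
$S_{i,k_i}\to S_i(F)$ \cite{BlJ}. Expanding the determinants, we find for fixed
$N$ that
\[
\Psi^\cp\le\sum_iN_iS_{i,k_i}\log\rho^2+O(1)\quad\text{on }\Omega_\rho^N
\]
as $\rho\to0$. So $Z_{N,-\gamma}<\infty$ forces
$\gamma\sum_iN_iS_{i,k_i}\le NA_{X,\Delta}(F)$. Let $N\to\infty$ and take the
infimum over $F$.
\end{proof}

\subsection{Local estimates and the large deviation principle}

\begin{thm}\label{LDP}
Let $\beta>-\delta^\cp$. Then
$N^{-1}\log Z_{N,\beta}\to-\inf F_\beta^\cp\in\mathbb R$, and the laws
$(\delta_N)_*\mu_\beta^{(N)}$ satisfy an LDP with speed $N$ and rate function
$F^\cp_\beta-\inf F^\cp_\beta$.
\end{thm}

\begin{proof}
For $\Omega\subset Y^N$ put
$I_N(\Omega)=\int_\Omega e^{\beta\Psi^\cp}d\mu_0^{\otimes N}$. There is $s>1$
such that
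\begin{equation}\label{s}
Z_{N,s\beta}\le e^{CN}
\end{equation}
for large $N$. This follows from Theorem \ref{moment} if $\beta<0$, and from
$\Psi^\cp\le mN$ if $\beta\ge0$.

Fix $\mu\in\cP(Y)$. For a positive sequence $r_N\to0$, let
$\Omega_N=\{d_W(\delta_N,\mu)<r_N\}$. Sanov's theorem \cite{DeZ} gives
\begin{equation}\label{sanov}
\limsup_NN^{-1}\log\mu_0^{\otimes N}(\Omega_N)\le-\Ent(\mu|\mu_0).
\end{equation}
If $r_N\to0$ slowly enough, the limit exists and equality holds.

Suppose that $\mu$ has finite entropy. Let $\nu\le e^{CN}\mu_0^{\otimes N}$ be
probability measures which are carried by $\Omega_N$ and are symmetric in the
first $q$ variables. Theorem \ref{mean} applies to their marginals on
$Y^{N_i}$, and so
\begin{equation}\label{cpmean}
N^{-1}\int\Psi^\cp d\nu\to-\sum_iE_i(\mu).
\end{equation}

\smallskip\noindent\emph{Lower estimate.}
We claim that $\liminf N^{-1}\log I_N(\Omega_N)\ge-F^\cp_\beta(\mu)$ if
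$r_N\to0$ slowly enough. We may assume that $\mu$ has finite entropy. Let $\nu$
be $\mu_0^{\otimes N}$ conditioned on $\Omega_N$. By Jensen's inequality,
\[
\log I_N(\Omega_N)\ge\log\mu_0^{\otimes N}(\Omega_N)+\beta\int\Psi^\cp d\nu .
\]
The claim follows from Sanov's theorem and \eqref{cpmean}.

\smallskip\noindent\emph{Upper estimate.}
We claim that $\limsup N^{-1}\log I_N(\Omega_N)\le-F^\cp_\beta(\mu)$ for every
$r_N\to0$. By \eqref{s} and H\"older's inequality,
$I_N(\Omega_N)\le e^{CN}\mu_0^{\otimes N}(\Omega_N)^{1-1/s}$. With
\eqref{sanov}, this settles the case of infinite entropy.

Assume that the entropy is finite, and that $I_N(\Omega_N)\ge2e^{bN}$ along a
subsequence for some $b\in\mathbb R$. By \eqref{s}, for a large constant $t$,
\[
I_N\{\beta\Psi^\cp>tN\}\le e^{CN-(s-1)tN}\le e^{bN}.
\]
Thus $\Omega'_N=\Omega_N\cap\{\beta\Psi^\cp\le tN\}$ satisfies
$I_N(\Omega_N')\ge e^{bN}$. Let $\nu$ be the Gibbs measure conditioned on
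$\Omega'_N$. Then $\nu\le e^{(t-b)N}\mu_0^{\otimes N}$, and
\[
bN\le\log I_N(\Omega'_N)
=\beta\int\Psi^\cp d\nu-\Ent(\nu|\mu_0^{\otimes N})
\le\beta\int\Psi^\cp d\nu+\log\mu_0^{\otimes N}(\Omega_N).
\]
By \eqref{sanov} and \eqref{cpmean} we get $b\le-F_\beta^\cp(\mu)$, which
proves the claim.

\smallskip\noindent\emph{Conclusion.}
By the two estimates and a diagonal argument, the upper and lower limits in $N$
of $N^{-1}\log I_N\{d_W(\delta_N,\mu)<r\}$ both tend to $-F^\cp_\beta(\mu)$ as
$r\to0$. In particular $F_\beta^\cp$ is lower semicontinuous. It is finite at
$\mu_0$, and it is bounded below by \eqref{s}. Since $\cP(Y)$ is compact, the
usual covering argument \cite[Theorem 4.1.11]{DeZ} gives the large deviation
bounds for the measures $(\delta_N)_*I_N$, with rate $F^\cp_\beta$. Applied to
the whole space, they give the limit of $N^{-1}\log Z_{N,\beta}$. Dividing by
$Z_{N,\beta}$ completes the proof.
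\end{proof}

\subsection{Convergence to coupled K\"ahler--Einstein metrics}

By Theorem \ref{LDP}, if $F^\cp_\beta$ has a unique minimizer, then $\delta_N$
converges to it in probability.

\begin{proof}[Proof of Corollary \ref{cor1}]
By \cite[Proposition 3.4]{AN}, the unique minimizer is the measure of the
twisted coupled K\"ahler--Einstein metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
When the automorphism group is finite, a coupled K\"ahler--Einstein metric
exists if and only if $\delta^\cp>1$ \cite{Zh,FH}. By Theorem \ref{threshold},
this condition is uniform coupled Gibbs stability. In that case Theorem
\ref{LDP} applies with $\beta=-1$. The metric is unique \cite{HW}, and its
measure is the only minimizer of $F^\cp_{-1}$ \cite[\S4.1]{AN}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
Take $m=1$, $L_1=-(K_X+\Delta)$ and $N=N_1$. Then $\gamma_N^\cp$ is Berman's
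microscopic stability threshold and $\mu^{(N)}_{-1}$ is his canonical measure.
Theorem \ref{threshold} gives $\gamma=\delta$. The pair is K-semistable if and
only if $\delta\ge1$ \cite{FO,BlJ}, and K-stable if and only if $\delta>1$
\cite{LXZ}.

Assume $\delta>1$. Theorem \ref{LDP} applies with $\beta=-1$, and
$F_{-1}\circ\MA$ is the Mabuchi functional. The same theorem shows that
$F_{-1-\e}$ is bounded below for some $\e>0$, so the Mabuchi functional is
coercive. By \cite[\S\S4--5]{BBEGZ}, its unique minimizer is the
K\"ahler--Einstein metric.
\end{proof}

\end{document}
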